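\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ipotesi}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\B}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bI}{\mathbf I}
\newcommand{\bL}{\mathbf L}
\newcommand{\bPi}{\mathbf\Pi}
\newcommand{\ba}{\mathbf a}
\newcommand{\bk}{\mathbf k}
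\newcommand{\bt}{\mathbf t}
\newcommand{\br}{\mathbf r}
\newcommand{\bq}{\mathbf q}
\newcommand{\be}{\mathbf e}
\newcommand{\p}{\mathbf p}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\dT}{\,d\|T\|}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title[Currents with a Lipschitz semicalibration]{Rectifiability of the singular set for currents with a Lipschitz semicalibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the interior singular set of an $m$-dimensional integral current in a $C^{1,1}$ submanifold, semicalibrated by a Lipschitz $m$-form, is countably $(m-2)$-rectifiable. Even the bound $m-2$ on its dimension was known only for $C^{2,\alpha}$ forms. The hypothesis is sharp up to a logarithm: if the form has modulus of continuity $t|\log t|^{1+\eps}$, the singular set can have positive $m$-dimensional measure.
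\end{abstract}

\maketitle

We determine how regular a semicalibration has to be for Almgren's partial regularity theory to hold.

\begin{definition}\label{d:semi}
Let $m\geq2$ and let $\Sigma\subset\R^{m+n}$ be a $C^{1,1}$ submanifold. A \emph{semicalibration} is a continuous $m$-form $\omega$ on $\Sigma$ of comass at most $1$. An integral $m$-current $T$ supported in $\Sigma$ is \emph{semicalibrated} by $\omega$ if $\omega(\vec T)=1$ holds $\|T\|$-almost everywhere.
\end{definition}

A point of $\spt T\setminus\spt\partial T$ is regular if, near it, $T$ is an integer multiple of an embedded $C^1$ submanifold. The other points of $\spt T\setminus\spt\partial T$ form $\sing(T)$. A set is countably $k$-rectifiable if countably many Lipschitz images of $\R^k$ cover it up to an $\cH^k$-null set.

\begin{theorem}\label{t:main}
Let $\Sigma$, $\omega$ and $T$ be as in Definition \ref{d:semi}, with $\omega$ locally Lipschitz. Then $\sing(T)$ is countably $(m-2)$-rectifiable. In particular its Hausdorff dimension is at most $m-2$.
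\end{theorem}

\begin{theorem}\label{t:example}
For all $m\geq 2$, $n\geq1$ and $\eps>0$ there are a semicalibration $\omega$ on $\R^{m+n}$, with modulus of continuity $Ct|\log t|^{1+\eps}$ for small $t$, and a current $T$ semicalibrated by $\omega$, such that $\cH^m(\sing(T))>0$.
\end{theorem}

The dimension bound is due to Almgren for area minimizing currents \cite{Alm,DS}. Spolaor \cite{Sp} proved it for semicalibrated currents when $\Sigma\in C^{3,\alpha}$ and $\omega\in C^{2,\alpha}$. For area minimizers, rectifiability was obtained by De Lellis, Minter and Skorobogatova \cite{DSk,DMS} and by Krummel and Wickramasekera \cite{KW}. Minter, Parise, Skorobogatova and Spolaor \cite{MPSS} extended it to currents semicalibrated by a $C^{2,\alpha}$ form; to our knowledge this was the best result available. Both \cite{Sp} and \cite{MPSS} define semicalibrations as $C^1$ forms, and Theorem \ref{t:main} shows that no assumption beyond that definition is needed.

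Complex curves times $\R^{m-2}$ show that the dimension $m-2$ is optimal. Theorem \ref{t:example} is elementary. It refines the remark in \cite{MPSS} that every $C^{1,\alpha}$ graph is semicalibrated by a rough form; see \cite{GS} for almost minimizers with large singular sets.

We do not prove that $\sing(T)$ has locally finite $\cH^{m-2}$ measure, which as far as we know is open for smooth forms too. Two further results, known for $C^{2,\alpha}$ forms, are not extended here: the $\cH^{m-2}$-a.e.\ uniqueness of tangent cones \cite{MPSS} and the discreteness of $\sing(T)$ for $m=2$ \cite{DSS3}.

We divide the singular points of integer density into \emph{fast} and \emph{slow} ones, according to the rate at which $T$ approaches a plane. The proof then has three steps.
\begin{itemize}
\item[(CM)] Near fast points we construct a center manifold with log-Lipschitz tangent planes. In \cite{Sp} the center manifold needs three derivatives, because one works with the second order equation given by the first variation. We use instead that each tangent plane of $T$ maximizes $\omega$. This gives a \emph{first order} system for the height of $T$ over the center manifold, whose coefficients contain no derivative of $\omega$.
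\item[(UC)] A Carleman estimate, proved directly on the current, shows that at a singular point this height cannot vanish to infinite order.
\item[(FR)] At every point we prove that the pinching of a frequency function is summable over the scales and controls the Jones $\beta$-numbers. At slow points the errors in the frequency identities need not be summable. We compensate them with a small power of the density excess. This replaces, as far as rectifiability is concerned, the analysis of cones of planes in \cite{DMS,KW,MPSS}.
\end{itemize}

Several tools come from earlier work. Center manifolds and frequency functions are Almgren's, and the frequency relative to planes was introduced in \cite{KW}. The Poincar\'e inequality at points of maximal density is from \cite[Section 1]{Sp}. Deriving a Carleman estimate from inner and outer variations is an idea of Halavati and Spolaor \cite{HS}. The radial vector field that we use for variable coefficients is classical \cite{AKS,GL}, and unique continuation for scalar equations with log-Lipschitz coefficients is proved in \cite{Je}. A frequency computed directly on a varifold, relative to a center built from stopping radii, also appears in \cite{OA}. The passage from pinching to $\beta$-numbers follows \cite{NV,DMSV}. Multiple valued functions enter only through the approximation theorem of \cite{DSS2}.

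We begin with the Lipschitz version of two observations in \cite{DSS1}. For a vector $v$, we write $v^\perp=v^\perp(q)$ for its component orthogonal to the tangent plane of $T$ at $q$.

\begin{lemma}\label{l:red}
In Theorem \ref{t:main} we may assume that $\Sigma=\R^{m+n}$, that $\spt T$ is compact and that $\omega$ is globally Lipschitz. Then, with $\Omega=C(m,n)\operatorname{Lip}(\omega)$, we have $|\omega_p-\omega_q|\leq\Omega|p-q|$ and
\begin{equation}\label{e:Om}
\mathbf M(T)\leq\mathbf M(T+\partial S)+\Omega\,\mathbf M(S),\qquad
\Big|\int\dv_TX\dT\Big|\leq\Omega\int|X^\perp|\dT
\end{equation}
for all compactly supported integral $(m+1)$-currents $S$ and all $X\in C^1_c(\R^{m+n}\setminus\spt\partial T;\R^{m+n})$.
\end{lemma}

\begin{proof}
Restrict $T$ to a small ball. There, precompose $\omega$ with the orthogonal projections onto the tangent spaces of $\Sigma$, which are Lipschitz. Extend the result to a Lipschitz form on $\R^{m+n}$, and compose with the nearest point projection onto the convex set of covectors of comass at most $1$. Mollifying $\omega$ gives $|\partial S(\omega)|\leq\Omega\mathbf M(S)$, and the first inequality follows from $\mathbf M(T)=T(\omega)$. For the second, take as $S$ the current swept by $T$ under the flow of $X$ in time $t$. Its mass is at most $|t|\int|X^\perp|\dT+o(t)$.
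\end{proof}

\subsection*{Plan of the paper}
Section \ref{s:pre} contains the basic estimates and a rectifiability criterion. Part 1 is devoted to (CM): the construction and the statements are in Section \ref{s:cm}, the proofs in Section \ref{s:cmp}. Part 2 contains (UC) in Section \ref{s:uc}, (FR) in Sections \ref{s:fast} and \ref{s:slow}, and the proofs of the two theorems in Section \ref{s:end}.

\section{Excess and height}\label{s:pre}

\subsection{Notation and first reductions}
We write $\B_r(p)$ and $B_r(x)$ for balls of $\R^{m+n}$ and $\R^m$, and set $\bC_r(x)=B_r(x)\times\R^n$ and $\pi_0=\R^m\times\{0\}$. The orthogonal projection onto a plane $\pi$ is $\p_\pi$. Both $a\lesssim b$ and $a=O(b)$ mean $|a|\leq Cb$, where $C$ depends only on $m,n$ and the integer $Q$ below, unless stated otherwise. For a function of the radius we set
\[
\dot f=r\,\frac{df}{dr}.
\]

By \eqref{e:Om}, $T$ has bounded mean curvature. We therefore have the monotonicity formula, the upper semicontinuity of the density $\Theta$, the lower bound $\|T\|(\B_r(p))\gtrsim r^m$ for $p\in\spt T$ and small $r$, and Allard's theorem; see \cite{Sim}. Consider semicalibrated cycles $T_k$ with locally bounded masses and $\Omega_k\to0$. A subsequence converges to an integral cycle calibrated by a constant form. Since $\|T_k\|(f)=T_k(f\omega_k)$, the masses converge, and hence so do the supports and the excesses relative to a fixed plane.

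\begin{lemma}\label{l:rigid}
Let $f_1,\dots,f_{m-1}$ be vectors sufficiently close to an orthonormal family, and let $p\in\R^{m+n}$. There is an $m$-vector $\xi$ such that
\[
|\vec T(q)-\xi|\lesssim\sum_j|f_j^\perp(q)|+\Omega|q-p|\qquad\text{for $\|T\|$-a.e. }q.
\]
\end{lemma}

\begin{proof}
We may assume that the $f_j$ are orthonormal. Let $e$ be the vector representing the linear form $v\mapsto\omega_p(f_1\wedge\dots\wedge f_{m-1}\wedge v)$, and set $\xi=f_1\wedge\dots\wedge f_{m-1}\wedge e$. It suffices to consider points where $\sum|f_j^\perp|$ is small. There $\vec T=f_1'\wedge\dots\wedge f_{m-1}'\wedge e'$, with orthonormal factors and $|f'_j-f_j|\lesssim\sum_i|f_i^\perp|$. The form $v\mapsto\omega_q(f_1'\wedge\dots\wedge f_{m-1}'\wedge v)$ has norm at most $1$ and equals $1$ at $e'$. So it is represented by $e'$, and $|e-e'|$ obeys the required bound.
\end{proof}

If $m=2$, we apply Theorem \ref{t:main} to $T\times\cur{[0,1]}$ and $\omega\wedge dt$, and find that $\sing(T)$ is countable. So we assume $m\geq3$.

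By Lemma \ref{l:rigid}, a tangent cone invariant along $m-1$ directions is a plane with integer multiplicity. Naber and Valtorta \cite{NV} proved that, for an integral varifold with bounded mean curvature, the points having no such tangent cone form a countably $(m-2)$-rectifiable set. This takes care of the points of non-integer density. Points of density $1$ are regular. After localizing around a point of integer density $Q$, rescaling and using monotonicity, we are left with the following situation.

\begin{ipotesi}\label{a:main}
We have $m\geq3$, $Q\geq2$, $\Omega\leq\frac12$ and $\spt\partial T\cap\B_2=\emptyset$. Moreover $\|T\|(\B_r(p))\leq(Q+\frac12)|B_r|$ whenever $\B_r(p)\subset\B_2$. The set to be shown rectifiable is
\[
Z=\{p\in\sing(T)\cap\B_1:\ \Theta(T,p)=Q\}.
\]
\end{ipotesi}

\subsection{Estimates at points of density $Q$}
The excess is
\[
\bE(p,r,\pi)=r^{-m}\int_{\B_r(p)}|\vec T-\vec\pi|^2\dT,\qquad\bE(p,r)=\min_\pi\bE(p,r,\pi).
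\]
Let $\phi(s)=(1-s)_+^3$ and $\psi=-\phi'$, so that $\phi\leq\psi$. For $p\in Z$ we put $\phi_r(q)=\phi(|q-p|^2/r^2)$, define $\psi_r$ likewise, and set
\begin{gather*}
H(p,r)=\min_\pi r^{-m-2}\int\psi_r|\p_{\pi^\perp}(q-p)|^2\dT,\qquad
G(p,r)=r^{-m-2}\int\psi_r|(q-p)^\perp|^2\dT,\\
\theta(p,r)=r^{-m}\int\phi_r\dT-Q\int_{\R^m}\phi(|x|^2)\,dx+C_1r^2 .
\end{gather*}

\begin{lemma}\label{l:basic}
There are constants $C_1$, $K\geq8$, $r_*>0$ and $0<\gamma\leq\frac1{2m}$ such that the following holds for $p\in\spt T\cap\B_{3/2}$ and $r\leq r_*$.
\begin{itemize}
\item[(i)] For every affine plane $q_0+\pi$, with $\pi$ suitably oriented,
\[
\bE(p,r,\pi)\lesssim r^{-m-2}\int_{\B_{2r}(p)}\dist(q,q_0+\pi)^2\dT+r^2.
\]
\item[(ii)] For every $\pi$, $\ r^{-m}\int_{\B_r(p)}|\vec T-\vec\pi|^3\dT\lesssim(\bE(p,6r,\pi)+r^2)^{1+\gamma}$.
\item[(iii)] For every $\eta>0$ there is $\eps>0$ with this property. If $p\in Z$ and $\bE(p,Kr,\pi)+r\leq\eps$, then $\spt T\cap\B_{4r}(p)$ lies within $\eta r$ of $p+\pi$, and the part of $T$ in $\B_{4r}(p)$ projects with multiplicity $Q$ on the disk $\B_{3r}(p)\cap(p+\pi)$.
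\item[(iv)] If $p\in Z$, then $\theta(p,0^+)=0$ and
\begin{gather*}
\dot\theta=2G+O(rG^{1/2}+r^2),\qquad\dot\theta\geq G+r^2,\qquad G(p,r)\lesssim\theta(p,2r),\\
H(p,r)+\theta(p,r)\lesssim\bE(p,Kr)+r^2.
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
(i) For unoriented planes this is \cite[Lemma 22.2]{Sim}. Orient $\pi$ so that $\omega_p(\vec\pi)\geq0$. Then $\omega(\vec T+\vec\pi)\geq\frac12$ in $\B_r(p)$. Thus $\vec T$ stays away from $-\vec\pi$, and the oriented and unoriented tilts are comparable.

(ii) By the mass bound we may assume that the right side is small. Rescale to $p=0$, $r=1$, $\pi=\pi_0$. Along a sequence for which the right side tends to zero, a subsequence converges in $\B_6$ to a cycle with constant tangent plane, that is, to a locally finite sum of planes parallel to $\pi_0$. Choose $a\in(1,2)$ different from their distances to the origin. For a suitable $t\in(4,5)$, the restriction $S$ of $T$ to $B_t\times\{|y|<a\}$ eventually has no boundary in $\bC_4$, and projects there onto $Q'\cur{B_4}$ with $1\leq Q'\lesssim1$. It is semicalibrated, so it satisfies \eqref{e:Om}, and its excess $E$ in $\bC_4$ is small.

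Under these hypotheses, \cite[Theorem 1.4]{DSS2} gives a $Q'$-valued map $f$ with $\operatorname{Lip}(f)\lesssim E^{\beta}$, for some $\beta=\beta(m,n,Q')>0$, and a closed set $\mathcal K\subset B_1$ over which $S$ is the graph of $f$, such that
\[
|B_1\setminus\mathcal K|+\Big|\|S\|(\bC_1)-Q'|B_1|-\tfrac12\int_{B_1}|Df|^2\Big|\lesssim E^\beta(E+\Omega^2).
\]
The Taylor expansion of the area over $\mathcal K$ gives the same bound for $\|S\|((B_1\setminus\mathcal K)\times\R^n)$. Over $\mathcal K$ we have $|\vec T-\vec\pi_0|\lesssim E^\beta$. This proves (ii).

(iii) We argue by compactness again. The limit is a sum of parallel planes in $\B_K$, and the plane through the origin has multiplicity at least $Q$. For $K=K(m)$ large, the mass bound forces this multiplicity to be $Q$ and excludes any other plane meeting $\B_5$.

(iv) Let $p=0$. Testing \eqref{e:Om} with $\phi_r(q)q$ gives $\dot\theta=2G+O(rG^{1/2})+2C_1r^2$. For $C_1$ large this proves the first two claims. The third follows since $G(s)\gtrsim G(r)$ for $s\in[r,2r]$.

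For the last one, let $\pi$ realize $\bE(Kr)$ and write $q=x+y\in\pi\oplus\pi^\perp$. We may assume that (iii) applies, since otherwise the claim is trivial. Then, for $s\leq2r$,
\begin{equation}\label{e:degree}
\theta(s)=s^{-m}\int_{\B_{4r}}\big[\phi(|q|^2/s^2)-\phi(|x|^2/s^2)\langle\vec T,\vec\pi\rangle\big]\dT+C_1s^2.
\end{equation}
As $\phi$ is nonincreasing and $1-\langle\vec T,\vec\pi\rangle=\frac12|\vec T-\vec\pi|^2$, we get $\theta(2r)\lesssim\bE(Kr)+r^2$. The bound on $H$ follows from
\begin{equation}\label{e:y}
|y|\lesssim|q^\perp|+|q|\,|\vec T-\vec\pi| .\qedhere
\end{equation}
\end{proof}

\begin{definition}
A point $p\in Z$ is \emph{fast} if it belongs, for some integer $M\geq 1/r_*$, to
\[
Z_M=\{p\in Z:\ H(p,r)\leq Mr^{5/4}\text{ for all }r\leq1/M\}.
\]
Otherwise it is \emph{slow}. All these sets are Borel.
\end{definition}

\subsection{A rectifiability criterion}
Let $\mu$ be a finite measure with bounded support in $\R^d$, $d\geq m$, and let $b$ be its barycenter. Denote by $\lambda_1\geq\lambda_2\geq\dots$ the eigenvalues of the form $e\mapsto\int((z-b)\cdot e)^2d\mu(z)$, and by $e_j$ corresponding orthonormal eigenvectors. If $\lambda_{m-1}>0$, the functions $c_j(z)=\lambda_j^{-1}(z-b)\cdot e_j$, $j\leq m-1$, satisfy
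\begin{equation}\label{e:cj}
\int c_j\,d\mu=0,\qquad\int c_j(z)\,z\,d\mu=e_j,\qquad\int c_j^2\,d\mu\leq\lambda_{m-1}^{-1}.
\end{equation}

\begin{lemma}\label{l:crit}
Let $S\subset\R^d$ be a Borel set and $\Psi(z,r)\in[0,\infty]$ a Borel function. Assume that for each $z_0\in S$ there are $r_0,\eta>0$ such that $\int_0^{r_0}\Psi(z_0,r)\frac{dr}r<\infty$ and
\begin{equation}\label{e:crit}
\eta\,\lambda_{m-1}(\mu)\leq r^2\int\Psi(z,8r)\,d\mu(z)
\end{equation}
for all $r<r_0$ and all finite measures $\mu$ concentrated on $\{z\in S:|z-z_0|<r\}$. Then $S$ is countably $(m-2)$-rectifiable.
\end{lemma}

\begin{proof}
Let $k=m-2$. A Borel set is countably $k$-rectifiable if all its closed subsets $F$ with $\cH^k(F)<\infty$ are \cite[Theorem 1.1]{DF}. Such an $F\subset S$ is, up to a null set, a countable union of Borel sets $F_j$ whose points $z$ satisfy
\[
\cH^k(F\cap B_r(z))\leq jr^k\quad(r\leq1/j),\qquad\int_0^{1/j}\Psi(z,8r)\frac{dr}r\leq j.
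\]
Let $\mu$ be the restriction of $\cH^k$ to $F_j$. By Fubini's theorem,
\[
\int\!\int_0^{1/j}r^{-k}\int_{B_r(z_0)}\Psi(z,8r)\,d\mu(z)\,\frac{dr}r\,d\mu(z_0)\leq j^2\mu(F_j)<\infty.
\]
Set $\beta^2(z_0,r)=\inf_Lr^{-k-2}\int_{B_r(z_0)}\dist(z,L)^2d\mu$, where $L$ ranges over affine $k$-planes. It equals $r^{-k-2}\sum_{i\geq m-1}\lambda_i$, the $\lambda_i$ being those of $\mu$ restricted to $B_r(z_0)$. So \eqref{e:crit} gives $\int_0^1\beta^2(z_0,r)\frac{dr}r<\infty$ for $\mu$-a.e.\ $z_0$. By the theorem of Azzam and Tolsa \cite{AT}, a set of finite $\cH^k$ measure with this property is rectifiable.
\end{proof}

\part{The center manifold}

\section{Construction algorithm and main estimates}\label{s:cm}

\subsection{The construction}
We first choose coordinates near a fast point.

\begin{lemma}\label{l:chart}
Let $p_0\in Z_M$ and $\bar\eps>0$. After a rigid motion and a dilation that send $p_0$ to $0$, and after restricting $T$ to a neighborhood of $B_8\times\{|y|\leq\frac12\}$, the following holds.
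\begin{itemize}
\item[(a)] In $\bC_8$ the current $T$ has no boundary, projects onto $Q\cur{B_8}$, is supported in $\{|y|\leq\frac12\}$, and $\int_{\bC_8}|\vec T-\vec\pi_0|^2\dT\leq\bar\eps$.
\item[(b)] If $(z,y_z)\in Z_M\cap\spt T\cap\bC_1$, then $|y-y_z|\leq|x-z|$ on $\spt T\cap\bC_8$, and
\[
\min_\pi\int_{\bC_\rho(z)}|\vec T-\vec\pi|^2\dT\leq\bar\eps\rho^{m+1}\qquad\text{for all }\rho\leq4.
\]
\end{itemize}
\end{lemma}

We denote by $\Gamma\subset B_1$ the set of the points $z$ in (b). Functions and sets in $\R^m$ are identified with their pullbacks to $\R^{m+n}$.

\begin{definition}[Stopping balls]
For $x\in B_3$ and $\rho\leq1$, the ball $B_\rho(x)$ is \emph{bad} if
\[
\min_\pi\int_{\bC_\rho(x)}|\vec T-\vec\pi|^2\dT>\rho^{m+1}.
\]
Let $\ell(x)$ be the supremum of the bad radii at $x$, with $\ell(x)=0$ if there are none. Note that $\ell\leq\bar\eps^{1/(m+1)}$. By Vitali's lemma we fix disjoint bad balls $B^i=B_{\rho_i}(x_i)$, with $x_i\in B_2$ and $2\rho_i>\ell(x_i)$, such that the concentric balls $5B^i$ cover $B_2\cap\{\ell>0\}$.
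\end{definition}

\begin{definition}[Center manifold]
Define the average $\bar u\in L^1(B_8;\R^n)$ of $T$ by
\[
Q\int\zeta\bar u\,dx=\int\zeta(x)\,y\,\langle\vec T,\vec\pi_0\rangle\dT\qquad\text{for all }\zeta\in C_c(B_8).
\]
Fix a kernel in $C_c^\infty(B_1)$ with integral $1$ and vanishing first and second moments. Let $u_k$ be the convolution of $\bar u$ with this kernel at scale $2^{-k}$. Put $S_k=\{x\in B_3:\ell(x)<2^{-k}\}$. Let $\chi_k$ be a cutoff equal to $1$ within distance $2^{-k}$ of $S_k$ and to $0$ beyond distance $2^{1-k}$, with $|D^j\chi_k|\lesssim2^{jk}$ for $j\leq2$. The \emph{center manifold} $\cM$ is the graph of
\[
u=u_2+\sum_{k\geq2}\chi_k(u_{k+1}-u_k).
\]
\end{definition}

We shall see that $u$ is $C^1$ with small gradient. Let $\vec\cM(x)$ orient the tangent plane of $\cM$ at $(x,u(x))$. At a point $(x,y)$ of $T$ we define the \emph{height} and the \emph{tilt}
\[
w=y-u(x),\qquad\bt=|\vec T-\vec\cM(x)|.
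\]
On $\cG=\{\bt\leq\frac1{10}\}$, the tangent plane of $T$ is the positively oriented graph of a matrix $Du(x)+W$, and $|W|$ is comparable to $\bt$. We put $W=0$ off $\cG$. Finally, $\sigma$ is the restriction to $\cG$ of $\langle\vec T,\vec\pi_0\rangle\|T\|$. On $\cG$ it is comparable to $\|T\|$.

\subsection{The first order system}
For $B\in\R^{n\times m}$ let $\xi(B)$ be the wedge product of the columns of $\binom{I}{B}$. Set $J(B)=|\xi(B)|$ and
\[
F(p,B)=J(B)-\omega_p(\xi(B))\geq0 .
\]
For $\|T\|$-a.e.\ $p\in\cG$ the function $F(p,\cdot)$ vanishes at $Du+W$. Hence
\begin{equation}\label{e:crit0}
D_BF(p,Du+W)=0.
\end{equation}
With $g=I+B^tB$ and $Y=g^{-1}B^tW$, differentiating $J=\sqrt{\det g}$ twice gives
\[
D^2J(B)(W,W)=J\operatorname{tr}\big(g^{-1}W^t(I+BB^t)^{-1}W\big)+J\big[(\operatorname{tr}Y)^2-\operatorname{tr}(Y^2)\big].
\]
The last bracket is a linear combination of the $2\times2$ minors of $W$, and so is the second derivative of $\omega_p(\xi(B))$. Therefore $\bL(x):=D_B^2F((x,u(x)),Du(x))$ splits as $\bL=\ba-\bk$, where, summing over repeated indices,
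\[
\ba(W,W')=A^{ab}h_{\alpha\beta}W_a^\alpha W_b'^\beta,\qquad\bk(W,W')=k^{ab}_{\alpha\beta}W_a^\alpha W_b'^\beta .
\]
Here $A=Jg^{-1}$ and $h=(I+BB^t)^{-1}$ at $B=Du(x)$, while $k$ is antisymmetric in $(a,b)$ and in $(\alpha,\beta)$. The coefficients $A,h,k$ are Lipschitz functions of $(x,u(x),Du(x))$. Since $\bk(V,V)=0$ when $V$ has rank one, for any orthonormal $e_1,\dots,e_{m-1}\in\R^m$ we have
\begin{equation}\label{e:ell}
|W|\lesssim|\bL W|+\sum_{j\leq m-1}|We_j|.
\end{equation}
The failure of the equation $\bL W=0$ is measured by the \emph{residual}
\[
\br=|\bL W|+\bt^2.
\]

\begin{theorem}[Estimates for the center manifold]\label{t:cm}
Given $c_0>0$, let $\bar\eps$ be sufficiently small. Then $u\in C^1(B_3)$, $|Du|\leq c_0$, and $Du$ has modulus of continuity $Ct\log(10/t)$. Moreover:
\begin{itemize}
\item[(i)] if $z\in\Gamma$, then $u(z)=y_z$, $|w|\leq2|x-z|$ on $\spt T$, and $|x_i-z|\geq10\rho_i$ for all $i$;
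\item[(ii)] $\rho_i^{m+1}\lesssim\int_{B^i}\bt^2\dT$ for all $i$;
\item[(iii)] for every Borel function $f\geq0$ vanishing outside $B_2$,
\[
\int f\,\br^2\dT\lesssim\int f|w|^2\dT+\sum_i\Big(\sup_{5B^i}f\Big)\int_{B^i}\big(|w|^2+\rho_i^\gamma\bt^2\big)\dT .
\]
\end{itemize}
\end{theorem}

We fix $c_0$ so small that the eigenvalues of $A$ and $h$ lie in $[\frac9{10},\frac{11}{10}]$. The next statement replaces the outer variation, the inner variation and the divergence theorem.

\begin{proposition}[Variational identities]\label{p:var}
Let $U\Subset B_2$ be open, and let $s,\Phi>0$ and $\Lambda,\delta\geq0$ be continuous functions on $\overline U$. Assume $|w|\lesssim s$ on $\spt T$ above $U$. Let $\tilde A,\tilde h,\tilde k\in C^1(\overline U)$ have the symmetries of $A,h,k$. Assume that they are $O(1)$, that they differ from $A,h,k$ by $O(\delta)$, and that their derivatives are $O(\Lambda)$. Let $\tilde\ba$ be the form built from $\tilde A,\tilde h$, and set
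\[
\bq=\bt^2+s^{-2}|w|^2,\qquad\Err=\int_U\Phi\big[(s\Lambda+\delta)\bq+\bq^{1/2}\br\big]\dT .
\]
Let the function $\varphi$ and the vector fields $Y,X$ be $C^1$ on $\R^m$, vanish outside $U$, and satisfy
\[
|\varphi|+s|D\varphi|+s^{-1}|Y|+|DY|+s|X|+s^2|DX|\lesssim\Phi .
\]
Then $\int_{U\setminus\cG}\Phi\bq\dT\lesssim\Err$, and
\begin{align}
\int\tilde\ba(W,\varphi W+w\otimes\nabla\varphi)\,d\sigma&=O(\Err),\label{e:O}\\
\int\big[2\tilde\ba(W,W\,DY)-\tilde\ba(W,W)\dv Y\big]d\sigma&=O(\Err),\label{e:I}\\
\int\big[\tilde h(w,w)\dv X+2\tilde h(w,WX)\big]d\sigma&=O(\Err).\label{e:V}
\end{align}
\end{proposition}

\section{Proofs of the main estimates}\label{s:cmp}

\begin{proof}[Proof of Lemma \ref{l:chart}]
For $p\in Z_M$ and small $r$, Lemma \ref{l:basic}(i) gives $\bE(p,r)\lesssim Mr^{5/4}$. By the lower mass bound, the optimal planes at consecutive dyadic scales differ by $O(M^{1/2}r^{5/8})$. They converge to a plane $\pi(p)$, and
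\[
\bE(p,r,\pi(p))\leq C_Mr^{5/4},\qquad|\vec\pi(p)-\vec\pi(p_0)|\leq C_M|p-p_0|^{5/8}.
\]
By Lemma \ref{l:basic}(iii), for all $r$ below a threshold depending only on $M$, the set $\spt T\cap\B_{4r}(p)$ lies within $r/100$ of $p+\pi(p)$, and the projection has multiplicity $Q$. It now suffices to take $\pi_0=\pi(p_0)$ and to dilate by a large factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cm}]
Let $T^0=\langle\vec T,\vec\pi_0\rangle$. Let $T^1\in\R^{n\times m}$ collect the components of $\vec T$ having exactly one vertical factor, so that $T^1=BT^0$ when $\vec T=\xi(B)/J(B)$. By Lemma \ref{l:chart}(a) and Stokes' theorem,
\begin{equation}\label{e:avg}
\int\zeta T^0\dT=Q\int\zeta\,dx,\qquad\int\zeta T^1\dT=Q\langle D\bar u,\zeta\rangle\qquad\text{for }\zeta\in C^1_c(B_8).
\end{equation}

\emph{Step 1: the average is close to quadratic polynomials.}
Let $x\in B_3$ and $\ell(x)<\rho\leq1$. Since $\|T\|(\bC_\rho(x))\geq Q|B_\rho|$, the optimal planes in $\bC_\rho(x)$ and $\bC_{2\rho}(x)$ differ by $O(\rho^{1/2})$ when $2\rho\leq1$. At any fixed radius the optimal plane tends to $\pi_0$ as $\bar\eps\to0$. Summing over dyadic radii, we see that for small $\bar\eps$ the optimal plane $\pi$ in $\bC_\rho(x)$ is within $\frac1{10}$ of $\pi_0$. So it is the graph of a matrix $B_0=O(1)$. From \eqref{e:avg} and $1-T^0\leq|\vec T-\vec\pi|^2+|\vec\pi-\vec\pi_0|^2$ we also get
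\begin{equation}\label{e:mass}
\|T\|(\bC_\rho(x))\lesssim\rho^m.
\end{equation}

For a vertical field $X=(0,\zeta(x))$, Taylor's formula gives
\[
\dv_TX=\big[DJ(B_0)T^0+D^2J(B_0)(T^1-B_0T^0)+O(|\vec T-\vec\pi|^2)\big]:D\zeta .
\]
This holds for every $\vec T$, being trivial far from $\vec\pi$. By \eqref{e:Om} and \eqref{e:avg},
\[
\dv\big(D^2J(B_0)D\bar u\big)=\dv f_1+f_0\qquad\text{in }B_\rho(x),
\]
where $f_1$ and $f_0$ are measures of mass $O(\rho^{m+1})$ and $O(\rho^m)$. The operator on the left has constant coefficients and is Legendre--Hadamard elliptic. Convolving the right side with its fundamental solution, we find a solution $v$ of the homogeneous system in $B_\rho(x)$ with $\int_{B_\rho(x)}|\bar u-v|\lesssim\rho^{m+2}$.

Set $\beta(\rho)=\inf_q\rho^{-m-2}\int_{B_\rho(x)}|\bar u-q|$, where $q$ ranges over polynomials of degree at most $2$. The first derivatives of $v-q$ solve the homogeneous system. Interior estimates therefore give $\sup_{B_{\rho/2}(x)}|D^3v|\lesssim\rho^{-m-3}\int_{B_\rho(x)}|v-q|$. Hence, for $\lambda\leq\frac12$,
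\[
\beta(\lambda\rho)\leq C\lambda\beta(\rho)+C\lambda^{-m-2}.
\]
We fix $\lambda$ with $C\lambda\leq\frac12$ and iterate from $\beta(1)\lesssim1$. This gives $\beta(\rho)\lesssim1$ for $\ell(x)<\rho\leq1$.

\emph{Step 2: regularity of $u$.}
The kernel reproduces quadratic polynomials. By Step 1,
\[
|D^j(\chi_k(u_{k+1}-u_k))|\lesssim2^{(j-2)k}\qquad\text{for }j=0,1,2.
\]
So $u\in C^1$, and the modulus of continuity of $Du$ is at most $C\sum_k\min\{t,2^{-k}\}\lesssim t\log(10/t)$.

If $x\in S_k$, then $\chi_j=1$ on $B_{2^{-k}}(x)$ for all $j\leq k$. On this ball, therefore, $u-u_k=O(4^{-k})$ and $Du-Du_k=O(2^{-k})$. For fixed $k$ and $\bar\eps\to0$ we have $S_k=B_3$ and, by \eqref{e:avg}, $Du_k\to0$. This gives $|Du|\leq c_0$. We also obtain
\begin{equation}\label{e:L1}
\int_{B_\rho(x)}|\bar u-u|\lesssim\rho^{m+2}\qquad\text{for }x\in B_2,\ \ell(x)<\rho\leq\tfrac14.
\end{equation}

For $x,\rho$ as in \eqref{e:L1}, let $\zeta\geq0$ be a standard mollifier supported in $B_\rho(x)$. Then $\langle D\bar u-Du,\zeta\rangle=O(\rho)$ by \eqref{e:L1}, and $\langle D\bar u,\zeta\rangle=B_0+O(\rho^{1/2})$ by \eqref{e:avg}. The oscillation of $Du$ on $B_\rho(x)$ is $O(\rho^{3/4})$. Thus $Du=B_0+O(\rho^{1/2})$ on this ball, and
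\begin{equation}\label{e:tilt}
\int_{B_\rho(x)}\bt^2\dT\lesssim\rho^{m+1}\qquad\text{for }x\in B_2,\ \ell(x)<\rho\leq\tfrac14.
\end{equation}

\emph{Step 3: proof of (i) and (ii).}
If $z\in\Gamma$, then $\ell(z)=0$ and $\int_{B_\rho(z)}|\bar u-y_z|\lesssim\rho^{m+1}$ by Lemma \ref{l:chart}(b). So \eqref{e:L1} gives $u(z)=y_z$, and the bound on $w$ follows. If $|x_i-z|<10\rho_i$, then $B^i\subset B_{11\rho_i}(z)$, whence $\rho_i^{m+1}<\bar\eps(11\rho_i)^{m+1}$. This is false for small $\bar\eps$.

Since $B^i$ is bad, comparison with $\vec\cM(x_i)$ and \eqref{e:mass} give
\[
\rho_i^{m+1}<2\int_{B^i}\bt^2\dT+C\rho_i^{m+3/2}.
\]
As $\rho_i$ is small, (ii) follows.

\emph{Step 4: proof of (iii).}
By \eqref{e:tilt} and a covering argument, $\bt=0$ and hence $\br=0$ almost everywhere above $B_2\setminus\bigcup_i5B^i$. Fix $i$ and write $\rho=\rho_i$. By \eqref{e:mass} and the lower mass bound, $O(1)$ balls $\B_\rho(p)$ with $p\in\spt T$ cover the support of $T$ above $5B^i$. In each of them we use Lemma \ref{l:basic}(ii), with the plane $\vec\cM(x_i)$ and the bound \eqref{e:tilt} at radius $11\rho$. We obtain
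\begin{equation}\label{e:t4}
\int_{5B^i}\bt^4\dT\lesssim\int_{5B^i}\bt^3\dT\lesssim\rho^{m+1+\gamma}.
\end{equation}

Let $\mathbf g(x)=D_BF((x,u(x)),Du(x))$. Since $D_BF$ is Lipschitz in $p$, \eqref{e:crit0} implies
\begin{equation}\label{e:lin}
|\mathbf g(x)+\bL(x)W|\lesssim|w|+\bt^2\qquad\text{a.e. on }\cG .
\end{equation}
Let $\zeta$ be a standard mollifier supported in $B^i$. By \eqref{e:tilt}, the part of $T$ above $B^i$ and outside $\cG$ has mass $O(\rho^{m+1})$. So \eqref{e:avg} and \eqref{e:L1} give
\[
\int\zeta\,d\sigma=Q+O(\rho),\qquad\int\zeta W\,d\sigma=Q\langle D\bar u-Du,\zeta\rangle+O(\rho)=O(\rho).
\]
The oscillations of $\mathbf g$ and $\bL$ on $5B^i$ are $O(\rho^{3/4})$. Integrating \eqref{e:lin} against $\zeta\,d\sigma$, we find
\[
\sup_{5B^i}|\mathbf g|\lesssim\rho^{3/4}+\rho^{-m}\int_{B^i}|w|\dT .
\]
Together with \eqref{e:mass}, \eqref{e:t4} and (ii), this yields
\[
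\int_{5B^i}(|\mathbf g|^2+\bt^4)\dT\lesssim\int_{B^i}\big(|w|^2+\rho^\gamma\bt^2\big)\dT.
\]
Since $\br\lesssim|w|+|\mathbf g|+\bt^2$ by \eqref{e:lin}, summing over $i$ proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:var}]
Off $\cG$ both $\bq$ and $\br$ are comparable to $1$. This gives the first claim. Let $dx=dx^1\wedge\dots\wedge dx^m$, and let $\iota_a$ be the contraction with the $a$-th coordinate vector. The image of $T$ under the $C^1$ diffeomorphism $(x,y)\mapsto(x,w)$ has no boundary above $B_2$. So we can apply Stokes' theorem to the $(m-1)$-forms
\[
\varphi\,\tilde k^{ab}_{\alpha\beta}\,w^\alpha dw^\beta\wedge\iota_a\iota_b\,dx,\qquad
\tilde k^{ab}_{\alpha\beta}\,dw^\alpha\wedge dw^\beta\wedge\iota_Y\iota_a\iota_b\,dx,\qquad
\tilde h(w,w)\,\iota_Xdx .
\]
Their differentials are $O(\Phi(1+s\Lambda))$, so the complement of $\cG$ contributes $O(\Err)$. On $\cG$ we have $dw=W\,dx$ along $T$. The terms in which a derivative falls on $\tilde k$ or $\tilde h$ are $O(\Phi s\Lambda\bq)$. Up to nonzero constant factors, the remaining terms are
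\[
\tilde\bk(W,\varphi W+w\otimes\nabla\varphi),\quad
2\tilde\bk(W,W\,DY)-\tilde\bk(W,W)\dv Y,\quad
\tilde h(w,w)\dv X+2\tilde h(w,WX),
\]
integrated against $\sigma$. This proves \eqref{e:V}, and also \eqref{e:O} and \eqref{e:I} with $\tilde\bk$ in place of $\tilde\ba$. Finally, $|(\tilde\ba-\tilde\bk)(W,V)|\lesssim(\br+\delta\bt)|V|$ for every matrix $V$, and the matrices $V$ that occur are $O(\Phi\bq^{1/2})$.
\end{proof}

\part{Proof of Theorem \ref{t:main}}

\section{Unique continuation}\label{s:uc}

In this section and the next we keep the setting of Part 1. For $z\in\Gamma$ let
\[
\varrho(x)=|A(z)^{-1/2}(x-z)|,\qquad U_r=\{\varrho<r\},\qquad\be(r)=\int_{U_r}(\bt^2+|w|^2)\dT .
\]
By Theorem \ref{t:cm}(i),
\begin{equation}\label{e:near}
5B^i\cap U_r\neq\emptyset\quad\Longrightarrow\quad B^i\subset U_{3r}\ \text{ and }\ \rho_i\leq r .
\end{equation}

\begin{proposition}[Finite order of vanishing]\label{p:uc}
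For every $z\in\Gamma$ there is $k$ such that $r^{-k}\be(r)$ is unbounded as $r\downarrow0$.
\end{proposition}

\begin{proof}
Let $z=0$ and suppose that $\be(r)=O(r^k)$ for every $k$. We show that $\be(r)=0$ for some $r>0$. Then $T$ is supported in $\cM$ near $(z,y_z)$, and this point is regular by the constancy theorem. That contradicts $z\in\Gamma$.

\emph{Step 1: reduction to a decay estimate.}
Define the nondecreasing function
\[
\be^*(r)=\be(r)+\sup\{\rho_i^{m+1}:5B^i\cap U_r\neq\emptyset\}+\sup\{|w(p)|^{m+2}:p\in\spt T\text{ above }U_r\}.
\]
If $B^i\subset U_{r'}$, then $\rho_i^{m+1}\lesssim\be(r')$ by Theorem \ref{t:cm}(ii). If $p\in\spt T$ and $\B_{|w(p)|/4}(p)$ lies above $U_{r'}$, then $|w(p)|^{m+2}\lesssim\be(r')$ by the lower mass bound. In particular $\be^*(r)\lesssim\be(3r)$, so $\be^*$ vanishes to infinite order too.

Let $\kappa=\gamma/(8(m+2))$. We claim that, for all small $R$ with $\be^*(R)>0$,
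\begin{equation}\label{e:claim}
\be^*(R-5d)\leq\tfrac12\be^*(R),\qquad\text{where }\tau=\be^*(R)^{-\kappa},\quad d=\tau^{-1/2}.
\end{equation}
For small $R$ we have $\tau\geq R^{-4}$, so $d\leq R^2$. When \eqref{e:claim} is iterated, the successive values of $d$ decrease geometrically and their sum is $O(R^2)$. Hence $\be^*(R/2)=0$, as required.

To prove \eqref{e:claim}, note that $\be^*(r)\leq\be^*(r)^{1/2}\tau^{-1/(2\kappa)}$ for $r\leq R$. By the infinite order of vanishing, for small $R$,
\begin{equation}\label{e:small}
\rho_i^\gamma\leq\varrho^2\tau^{-4}\ \text{ on }5B^i\cap U_R,\qquad|w|\leq\varrho^2\tau^{-4}\ \text{ on $\spt T$ above }U_R .
\end{equation}

\emph{Step 2: the weights.}
Below, functions of $r$ are evaluated at $r=\varrho(x)$, and the constants do not depend on $R$ or $\tau$. Set
\begin{gather*}
N=\tau^{2-\sqrt r},\qquad s=\frac rN,\qquad\epsilon=\frac{\sqrt r\log\tau}{N},\qquad\Lambda=\log\frac\tau r,\\
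\Phi=r^{2-m}\exp\Big(2\int_r^1N(t)\frac{dt}t\Big),\qquad\chi=\int_r^1\Phi(t)\frac{dt}t .
\end{gather*}
Then $\tau\leq N\leq\tau^2$ and
\[
\dot N=-\tfrac12\epsilon N^2,\qquad\dot\Phi=(2-m-2N)\Phi,\qquad\dot\chi=-\Phi .
\]
Since $(\Phi/N)^{\displaystyle\cdot}\leq-\Phi$, we have $0\leq\chi\leq\Phi/N$.

Let $\tilde A,\tilde h,\tilde k$ be the mollifications of $A,h,k$ at the scale $\tau^{-2}|x|$. As $A,h,k$ are log-Lipschitz, the new coefficients have derivatives $O(\Lambda)$ and differ from the old ones by $O(\tau^{-2}r\Lambda)$. So we may take $\delta=s\Lambda$ in Proposition \ref{p:var}. Norms and scalar products in $\R^n$ will be those of $\tilde h$. Put
\[
\mu=\tilde A\nabla\varrho\cdot\nabla\varrho,\qquad V=\varrho\,\mu^{-1}\tilde A\nabla\varrho .
\]
The function $\mu$ is comparable to $1$, and $V\cdot\nabla\varrho=\varrho$. If $\tilde A$ were $A(0)$, we would have $\mu=1$ and $V=x$. Since $\tilde A-A(0)=O(r\Lambda)$, it follows that
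\[
DV=I+O(r\Lambda),\qquad\dv(\mu\varrho^{-m}V)=O(r^{1-m}\Lambda).
\]

For small $r_0>0$ consider
\[
U=\{r_0<\varrho<R-d\},\qquad\mathcal A=\{2r_0\leq\varrho\leq R-2d\},\qquad\mathcal S=\{r_0/2<\varrho<R\}\setminus\mathcal A .
\]
There is a cutoff $\zeta$ equal to $1$ on $\mathcal A$, supported in $U$, with $s|D\zeta|\lesssim1$. All test functions and fields below are multiplied by $\zeta$. They satisfy the bounds of Proposition \ref{p:var}, because $r\Lambda\lesssim N$, and $|w|\leq s$ by \eqref{e:small}. Each integrand in \eqref{e:O}--\eqref{e:V} is $O(\Phi\bq)$. So we may compute on $\mathcal A$, where $\zeta=1$, up to errors of size
\[
\cR=\Err+\int_{\mathcal S}\Phi\bq\dT .
\]

\emph{Step 3: the Carleman estimate.}
Let $d\nu=\mu\Phi r^{-2}d\sigma$ and $\varphi=\Phi-(m-2)\chi$, so that $\dot\varphi=-2N\Phi$. We use \eqref{e:I} with $Y=\chi V$, \eqref{e:O} with $\varphi$, and \eqref{e:V} with $X=N\Phi\mu r^{-2}V$. The terms $O(r\Lambda)$ of Step 2 contribute $O(\Phi s\Lambda\bq)$ to the integrands. We obtain, in this order,
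\begin{align*}
\int_{\mathcal A}\varphi\,\tilde\ba(W,W)\,d\sigma-2\int_{\mathcal A}|WV|^2d\nu&=O(\cR),\\
\int_{\mathcal A}\varphi\,\tilde\ba(W,W)\,d\sigma-2\int_{\mathcal A}N\langle WV,w\rangle\,d\nu&=O(\cR),\\
\int_{\mathcal A}\big[(\dot N-2N^2)|w|^2+2N\langle WV,w\rangle\big]d\nu&=O(\cR).
\end{align*}
Subtract the first and third identities from the second and divide by $2$:
\[
\int_{\mathcal A}\big[|WV-Nw|^2-\tfrac12\dot N|w|^2\big]d\nu=O(\cR).
\]
Since $-\dot Nr^{-2}=\frac12\epsilon s^{-2}$, this bounds $\int_{\mathcal A}\epsilon\Phi s^{-2}|w|^2d\sigma$. Next, \eqref{e:O} with the test function $\epsilon\Phi$ and Young's inequality bound $\int_{\mathcal A}\epsilon\Phi\bt^2d\sigma$. The complement of $\cG$ is covered by the first claim of Proposition \ref{p:var}. Hence
\begin{equation}\label{e:carl}
\int_{\mathcal A}\epsilon\Phi\bq\dT\lesssim\cR .
\end{equation}

We now estimate $\Err$. On $U$ we have
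\[
s\Lambda\lesssim R^{1/4}\epsilon,\qquad\bq^{1/2}\br\leq R^{1/4}\epsilon\bq+R^{-1/4}\epsilon^{-1}\br^2 .
\]
By \eqref{e:small}, if $5B^i$ meets $U$, then it is contained in $\mathcal A\cup\mathcal S$, the functions $\Phi,\epsilon,s$ vary on it by bounded factors, and $\rho_i^\gamma\leq s^2$ there. Theorem \ref{t:cm}(iii) and the inequality $s^2\leq r\epsilon^2$ give
\[
\int_U\epsilon^{-1}\Phi\br^2\dT\lesssim\int_{\mathcal A\cup\mathcal S}\epsilon^{-1}s^2\Phi\bq\dT\leq R\int_{\mathcal A\cup\mathcal S}\epsilon\Phi\bq\dT .
\]
So $\Err\lesssim R^{1/4}\int_{\mathcal A\cup\mathcal S}\epsilon\Phi\bq\dT$. For small $R$, the part over $\mathcal A$ is absorbed in \eqref{e:carl}. Now let $r_0\downarrow0$. The weights grow at most like a power of $1/r$, so the contribution of the inner component of $\mathcal S$ tends to zero. We arrive at
\[
\int_{U_{R-2d}}\epsilon\Phi\bq\dT\lesssim\int_{U_R\setminus U_{R-2d}}\Phi\bq\dT\lesssim\tau^4R^{-2}\,\Phi(R-2d)\,\be(R).
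\]

\emph{Step 4: proof of \eqref{e:claim}.}
The function $\epsilon\Phi$ is decreasing, and $\Phi(R-4d)\geq e^{4\tau d/R}\Phi(R-2d)$. Therefore
\[
\be(R-4d)\lesssim\tau^8e^{-\sqrt\tau}\be(R).
\]
By \eqref{e:small}, the radii and heights that enter $\be^*(R-5d)$ are much smaller than $d$. So the two observations in Step 1 give $\be^*(R-5d)\lesssim\be(R-4d)$. Since $\tau\to\infty$ as $R\to0$, \eqref{e:claim} follows.
\end{proof}

\section{The frequency function at fast points}\label{s:fast}

Fix $z\in\Gamma$ and freeze the coefficients at $z$. Thus $\ba_z=\ba(z)$, and the scalar product of $\R^n$ is $h(z)$. In this section $\phi_r=\phi(\varrho^2/r^2)$ and $\psi_r=\psi(\varrho^2/r^2)$. For $r<\frac12$ define
\begin{align*}
\bH&=r^{-m}\int\psi_r|w|^2d\sigma,&\bD&=r^{2-m}\int\phi_r\,\ba_z(W,W)\,d\sigma,\\
\bP&=r^{-m}\int\psi_r\langle w,W(x-z)\rangle\,d\sigma,&\bG&=r^{-m}\int\psi_r|W(x-z)|^2d\sigma,
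\end{align*}
and $\cE(r)=r^{-m}\int_{U_r}(r^2\bt^2+|w|^2)\dT$. The \emph{frequency} is $\bI=\bD/(2\bH)$. Its \emph{pinching} is
\[
\bPi(z,r)=\frac{\bG}{\bH}-\frac{\bP^2}{\bH^2}=\frac1{\bH}\min_{\alpha\in\R}\ r^{-m}\int\psi_r|W(x-z)-\alpha w|^2d\sigma,
\]
with $\bPi=\infty$ if $\bH=0$. From now on, constants may depend on the base point.

\begin{proposition}\label{p:fast}
For $z\in\Gamma$ there is $r_0>0$ such that $\int_0^{r_0}\bPi(z,r)\frac{dr}r<\infty$ and
\[
0<\cE(3r)\lesssim\bH(r)\leq\bD(r)\lesssim\cE(r)\qquad\text{for all }r\leq r_0.
\]
\end{proposition}

\begin{proof}
We apply Proposition \ref{p:var} with the frozen coefficients and $U=U_r$, $s=r$, $\Phi=1$, $\Lambda=0$, $\delta=r^{3/4}$. By Theorem \ref{t:cm}(iii) and \eqref{e:near},
\begin{equation}\label{e:res}
r^{2-m}\int_{U_r}\br^2\dT\lesssim r^\gamma\cE(3r).
\end{equation}
Hence $r^{2-m}\Err\lesssim\cR(r):=r^{\gamma/2}\cE(3r)$. The choices $\varphi=\phi_r$, $Y=\phi_r(x-z)$ and $X=r^{-2}\psi_r(x-z)$ give
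\begin{equation}\label{e:ids}
\bD=2\bP+O(\cR),\qquad\dot\bD=4\bG+O(\cR),\qquad\dot\bH=2\bP+O(\cR).
\end{equation}
We also have
\begin{equation}\label{e:comp}
\bH+\bD+\bG\lesssim\cE(r),\qquad\cE(r/2)\lesssim\bH+\bD+\cR .
\end{equation}

By Proposition \ref{p:uc}, there are $k$ and arbitrarily small radii $r_0$ such that $\cE(r_0)>0$ and $\cE(s)\leq2(s/r_0)^k\cE(r_0)$ for $s\in[r_0,\frac14]$. The constants that follow do not depend on $r_0$. For $r\in[2r_0,12r_0]$, all of $\cE(r/2)$, $\cE(r)$, $\cE(3r)$ are comparable to $\cE(r_0)$. Using \eqref{e:comp}, the first identity in \eqref{e:ids} and $\bP^2\leq\bG\bH$, we get $\bH(r)\gtrsim\cE(r_0)$ for small $r_0$. So on this interval $\bI\leq I_0$ and $\cE(3r)\lesssim\bH(r)$, with $I_0$ independent of $r_0$.

Let $(r_1,12r_0]$ be the largest interval on which $\bI\leq I_0+1$ and $\cE(3r)\leq r^{-\gamma/4}\bH(r)$. On it, \eqref{e:ids} gives
\begin{equation}\label{e:ode}
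\dot\bH/\bH=2\bI+O(r^{\gamma/4}),\qquad\dot\bI=2\bPi+O(r^{\gamma/4}).
\end{equation}
For $r\in(r_1,2r_0]$ we deduce that $\bI(r)\leq I_0+\frac12$. By \eqref{e:comp} at the radius $6r$, we also get $\cE(3r)\lesssim\bH(6r)\lesssim\bH(r)$. Both bounds improve on the conditions that define $r_1$. Since $\bH$ and $\bI$ are continuous and $r^m\cE(r)$ is monotone, $r_1=0$.

Integrating \eqref{e:ode} and using $\bI\geq0$, we see that $\bPi/r$ is integrable and that $\bI$ has a limit at $0$. Theorem \ref{t:cm}(i) gives $\bH\lesssim r^2$, so this limit is at least $1$. Hence $\bH\leq\bD$ for small $r$.
\end{proof}

\begin{proposition}\label{p:fastrect}
The set $\Gamma$ is countably $(m-2)$-rectifiable.
\end{proposition}

\begin{proof}
The set $\Gamma$ is Borel, being the preimage of a Borel set under $z\mapsto(z,u(z))$. We verify \eqref{e:crit} with $\Psi=\bPi$. Quantities with no base point refer to $z_0\in\Gamma$. By Proposition \ref{p:fast}, for small $r$ the values of $\bH$, $\bD$ and $\cE$ at comparable radii are comparable.

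Let $z\in\Gamma\cap B_r(z_0)$, and let $\alpha_z$ be the minimizer in the definition of $\bPi(z,8r)$. Since $\bH(z,8r)\lesssim\cE(12r)\lesssim\bH(r)$,
\[
r^{-m}\int_{U_r}|W(x-z)-\alpha_zw|^2d\sigma\lesssim\bPi(z,8r)\,\bH(r).
\]
Suppose that \eqref{e:crit} fails for some $\mu$, with $\eta\leq1$. Integrate $W(x-z)-\alpha_zw$ against $c_j(z)\,d\mu(z)$. By \eqref{e:cj} and the Cauchy--Schwarz inequality, there are constants $a_j$ such that
\[
We_j=a_jw+R_j,\qquad r^{2-m}\int_{U_r}|R_j|^2d\sigma\lesssim\eta\,\bH(r),\qquad j\leq m-1.
\]
Comparing $L^2$ norms on $U_r$ gives $|a_j|\lesssim1/r$. By \eqref{e:ell}, $|W|\lesssim r^{-1}|w|+\sum_j|R_j|+\br$. Integrating over $U_{\delta r}$, for $\delta\in(0,1)$, and using \eqref{e:res}, we find
\[
\bD(\delta r)\lesssim\delta^2\cE(\delta r)+\delta^{2-m}(\eta+r^\gamma)\bH(r).
\]
Since $\cE(\delta r)\lesssim\bD(\delta r)$, we can fix $\delta$ so that the first term on the right is absorbed. As $\bD(\delta r)\geq c(\delta)\bH(r)$, we reach a contradiction when $\eta$ and $r$ are small. Lemma \ref{l:crit} concludes the proof.
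\end{proof}

\section{The frequency function at slow points}\label{s:slow}

We return to the notation of Section \ref{s:pre}. For a slow point $p$, choose in a Borel way planes $\pi=\pi(p,r)$ realizing $H(p,r)$, oriented as in Lemma \ref{l:basic}(i). We have $H(p,r)>0$ for all $r$, since otherwise $p$ would be fast. Write $q-p=x+y\in\pi\oplus\pi^\perp$ and define
\[
P=-r^{-m-2}\int\psi_r\,y\cdot(q-p)^\perp\dT,\qquad\nu=\frac\theta H,\qquad\Pi=\frac GH-\frac{P^2}{H^2}.
\]
Here $1+\nu$ plays the role of the frequency, and
\begin{equation}\label{e:Pi}
\Pi H=\min_{\alpha\in\R}\ r^{-m-2}\int\psi_r|(q-p)^\perp+\alpha y|^2\dT .
\end{equation}
The minimum is attained at $\alpha=P/H$, which satisfies $\alpha^2H\leq G$.

Fix a slow point $p=0$. We call a radius $r$ \emph{controlled} if
\[
H(s)\leq2(s/r)^{3/2}H(r)\qquad\text{for all }s\in[r,r_*].
\]

\begin{lemma}\label{l:ctrl}
At small controlled radii we have $r^{3/2}\lesssim H\lesssim1$ and
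\begin{equation}\label{e:ctrl}
\bE(20Kr,\pi)+\theta(20r)+r^{-m-2}\int_{\B_{5r}}|y|^2\dT\lesssim H .
\end{equation}
At almost all such radii,
\begin{equation}\label{e:ids2}
\theta=P+O(H^{1+\gamma}),\qquad\dot\theta=2G+O(H^{1+\gamma}),\qquad\dot H=2P+O(H^{1+\gamma}).
\end{equation}
Moreover $\dot H/H=2\nu+o(1)$ as $r\downarrow0$ along them.
\end{lemma}

\begin{proof}
The choice $s=r_*$ gives $r^{3/2}\lesssim H$. By Lemma \ref{l:basic}(i), $\bE(20Kr)\lesssim H$ and $\bE(r/4,\pi)\lesssim H$. So $\pi$ is within $O(H^{1/2})$ of the plane realizing $\bE(20Kr)$. Now \eqref{e:ctrl} follows from Lemma \ref{l:basic}(iv) and \eqref{e:y}. The lower mass bound then gives
\[
r^{-2}|y|^2\lesssim H^{2/(m+2)}\lesssim H^\gamma\qquad\text{on }\spt T\cap\B_{2r}.
\]
Note also that $rH^{1/2}\lesssim H^{7/6}\lesssim H^{1+\gamma}$. The formula for $\dot\theta$ is thus a consequence of Lemma \ref{l:basic}(iv).

The formula for $\theta$ is trivial unless $H$ is small, in which case \eqref{e:degree} holds. We insert there the expansions
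\begin{gather*}
\phi(|x|^2/r^2)=\phi_r+r^{-2}\psi_r|y|^2+O(r^{-4}|y|^4),\\
1-\langle\vec T,\vec\pi\rangle=\tfrac12|\vec T-\vec\pi|^2=\tfrac12\dv_Ty+O(|\vec T-\vec\pi|^3).
\end{gather*}
By Lemma \ref{l:basic}(ii) and the bounds on $y$,
\[
\theta=\tfrac12r^{-m}\int\phi_r\dv_Ty\dT-H+O(H^{1+\gamma}).
\]
Testing \eqref{e:Om} with $\phi_ry$ shows that the first term on the right is $H+P+O(rH^{1/2})$.

The function $H$ is locally Lipschitz. Where it is differentiable, its derivative can be computed with $\pi$ kept fixed. Testing \eqref{e:Om} with $\psi_r|y|^2q$ gives
\[
\dot H=2P-2r^{-m-4}\int\psi'(|q|^2/r^2)\,|y|^2|q^\perp|^2\dT+O(rH)=2P+O\big(H^\gamma\theta(4r)+rH\big).
\]
This completes \eqref{e:ids2}. Since $P^2\leq GH\lesssim\theta(2r)$ and $r^2\lesssim\theta$, it also shows that
\[
|\dot H/H-2\nu|\lesssim\min\{H^\gamma,\theta(4r)^{1/2}/H\}.
\]
The right side tends to $0$ with $r$, because $\theta(4r)$ does.
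\end{proof}

\begin{proposition}\label{p:slow}
At a slow point, all sufficiently small radii are controlled, and $(\Pi+G)/r$ is integrable near $r=0$.
\end{proposition}

\begin{proof}
The claim about $G$ follows from $\dot\theta\geq G$. Let $\kappa=\gamma/3$ and consider the locally Lipschitz function
\[
\Xi=\max\{\nu,\theta^\kappa\}+C_2\theta^\kappa .
\]
We claim that, for a large constant $C_2$,
\begin{equation}\label{e:lyap}
\dot\Xi\geq\Pi\qquad\text{at almost all small controlled radii.}
\end{equation}

Where $\nu\leq\theta^\kappa$ we have $1/H\leq\theta^{\kappa-1}$. Hence $\Pi\leq G/H\leq\theta^{\kappa-1}\dot\theta$, and \eqref{e:lyap} holds if $C_2\geq1/\kappa$.

Where $\nu>\theta^\kappa$ we have $H<\theta^{1-\kappa}$, so $H^\gamma\leq\theta^{2\kappa}$. By \eqref{e:ids2},
\[
\dot\nu=2\Pi+O(H^\gamma)\geq2\Pi-C\theta^{2\kappa}.
\]
Moreover $P/\theta=1+O(H^\gamma/\nu)=1+O(\theta^\kappa)$, so $P\geq\theta/2$ for small $r$. It follows that
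\[
\dot\theta\geq G\geq P^2/H\geq\tfrac14\nu\theta\geq\tfrac14\theta^{1+\kappa}.
\]
Thus $(\theta^\kappa)^{\displaystyle\cdot}\geq\frac\kappa4\theta^{2\kappa}$, and \eqref{e:lyap} holds if $C_2$ is large.

Since the point is slow, there are arbitrarily small $r_0$ with $H(s)\leq(s/r_0)^{5/4}H(r_0)$ for all $s\in[r_0,r_*]$. All radii near $r_0$ are controlled. Integrating $\dot H/H=2\nu+o(1)$ on short intervals to the right of $r_0$ gives $\nu(r_0)\leq\frac58+o(1)$. Hence $\Xi(r_0)\leq\frac58+o(1)$ as $r_0\to0$.

Let $(r_1,r_0]$ be a maximal interval of controlled radii. On it $\nu\leq\Xi\leq\Xi(r_0)$ by \eqref{e:lyap}, so $\dot H/H<\frac32$ if $r_0$ is small. Therefore $H(s)\leq(s/r)^{3/2}H(r)$ for all $r\in(r_1,r_0]$ and $s\in[r,r_*]$. If $r_1>0$, by continuity $r_1$ and the radii slightly below it would be controlled. So $r_1=0$, and \eqref{e:lyap} gives $\int_0^{r_0}\Pi\,\frac{dr}r\leq\Xi(r_0)$.
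\end{proof}

\begin{proposition}\label{p:slowrect}
The set of slow points is countably $(m-2)$-rectifiable.
\end{proposition}

\begin{proof}
We verify \eqref{e:crit} with $\Psi=\Pi+G$ at the slow point $p=0$. Let $r$ be small, and write $H=H(0,r)$, $\pi=\pi(0,r)$, $q=x+y$ and $\|f\|^2=r^{-m}\int_{\B_r}|f|^2\dT$. Since all small radii are controlled, Lemma \ref{l:basic}(iv) gives, for $\delta\in(0,1]$,
\begin{equation}\label{e:low}
\delta^{3/2}H\lesssim H(0,\delta r/K)\lesssim\bE(0,\delta r)+r^2.
\end{equation}
We will also use that $r^2/H\to0$ as $r\to0$.

\emph{Step 1: almost invariant directions.}
Let $z\in\B_r$ be a slow point, $\pi_z=\pi(z,8r)$ and $\alpha_z=(P/H)(z,8r)$. Lemma \ref{l:basic}(iv) and \eqref{e:ctrl} give $H(z,8r)\lesssim H$. Lemma \ref{l:basic}(i) gives $\bE(0,r,\pi_z)\lesssim H(z,8r)+r^2$. By \eqref{e:low}, we conclude that $H(z,8r)$ is comparable to $H$ and that $|\vec\pi_z-\vec\pi|^2\lesssim H$. In particular $\alpha_z^2H\lesssim G(z,8r)$.

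Put $v_z(q)=\alpha_z\big(y+\p_{\pi_z^\perp}(x-z)\big)$. Then
\[
\alpha_z\p_{\pi_z^\perp}(q-z)-v_z=\alpha_z(\p_{\pi_z^\perp}-\p_{\pi^\perp})y,
\]
and the squared norm of the right side is $O(\alpha_z^2H\cdot r^2H)$. Together with \eqref{e:Pi}, this yields
\[
\|(q-z)^\perp+v_z\|^2\lesssim r^2H\,\Psi(z,8r),\qquad\|v_z\|^2\lesssim r^2\Psi(z,8r).
\]
Suppose that \eqref{e:crit} fails for some $\mu$, with $\eta$ small. Set $V_j=\int c_j(z)v_z\,d\mu(z)$ for $j\leq m-1$. It has the form $V_j=a_jy+b_j(x)$, with $a_j\in\R$ and $b_j:\pi\to\R^{m+n}$ affine. By \eqref{e:cj},
\begin{equation}\label{e:Vj}
\|e_j^\perp-V_j\|^2\lesssim\eta H,\qquad\|V_j\|^2\lesssim\eta .
\end{equation}
In particular $\|e_j^\perp\|^2\lesssim\eta$. Lemma \ref{l:rigid} and \eqref{e:low} then give $H\lesssim\eta$. So Lemma \ref{l:basic}(iii) applies, and the projection on $\pi$ of the restriction of $\|T\|$ to $\B_r$ dominates Lebesgue measure on the disk of radius $r/2$.

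\emph{Step 2: bounds on $a_j$ and $b_j$.}
Since $|e_j^\perp-\p_{\pi^\perp}e_j|\lesssim|\vec T-\vec\pi|$, we have
\[
\|a_jy+b_j-\p_{\pi^\perp}e_j\|^2\lesssim H.
\]
By Lemma \ref{l:basic}(i) and \eqref{e:low}, the distance $f$ from any affine plane satisfies $\|f\|^2\gtrsim r^2H$. If $a_j\neq0$, we apply this to the graph of $-a_j^{-1}\p_{\pi^\perp}(b_j-e_j)$ and obtain $|a_j|\lesssim1/r$. Consequently $\|b_j-\p_{\pi^\perp}e_j\|^2\lesssim H$ and $\|b_j\|^2\lesssim\eta$. As $b_j$ is affine,
\[
r|Db_j|\lesssim H^{1/2},\qquad|b_j(0)|\lesssim\eta^{1/2}.
\]
The vectors $f_j=e_j-b_j(0)$ are therefore close to an orthonormal family, and
\begin{equation}\label{e:fj}
|f_j^\perp|\leq|e_j^\perp-b_j(0)|\lesssim|e_j^\perp-V_j|+r^{-1}|y|+r^{-1}H^{1/2}|x| .
\end{equation}

\emph{Step 3: contradiction.}
Fix $\delta\in(0,\frac12)$. Since $\dot H/H\geq-o(1)$, for $r$ small depending on $\delta$ we have $H(0,s)\leq2H$ for all $s\in[\delta r,r]$. By \eqref{e:ctrl}, the planes $\pi(0,s)$ at consecutive dyadic scales in this range differ by $O(H^{1/2})$. Hence
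\[
(\delta r)^{-m}\int_{\B_{\delta r}}|y|^2\dT\lesssim\delta^2|\log\delta|^2r^2H .
\]
Lemma \ref{l:rigid} in $\B_{\delta r}$, together with \eqref{e:low}, \eqref{e:Vj} and \eqref{e:fj}, now gives
\[
\delta^{3/2}H\lesssim\bE(0,\delta r)+r^2\lesssim\big(\delta^2|\log\delta|^2+\delta^{-m}\eta\big)H+r^2,
\]
with constants independent of $\delta$. This is false if we choose first $\delta$, then $\eta$, and then $r$ sufficiently small. Lemma \ref{l:crit} concludes the proof.
\end{proof}

\section{Conclusion and sharpness}\label{s:end}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:red} and the reductions of Section \ref{s:pre}, it suffices to treat the set $Z$ of Assumption \ref{a:main}. Its slow points form a countably $(m-2)$-rectifiable set by Proposition \ref{p:slowrect}. Each $Z_M$ is covered by countably many of the neighborhoods given by Lemma \ref{l:chart}. In each of them, $Z_M$ is the graph of the $C^1$ map $u$ over $\Gamma$, by Theorem \ref{t:cm}(i). Proposition \ref{p:fastrect} completes the proof.
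\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
Let $\mathcal K\subset(-\frac12,\frac12)$ be compact, nowhere dense and of positive length. Let $g:\R\to[0,1]$ be smooth, with zero set $\mathcal K$. For an integer $k\geq1/\eps$, set $f=\exp(-g^{-k})$ off $\mathcal K$ and $f=0$ on $\mathcal K$. Let $\varpi$ be an increasing concave modulus of continuity equal to $t|\log t|^{1+\eps}$ for small $t$. Then $f$ is smooth, and on $[-1,1]$
\[
|f'|\leq Cf|\log f|^{1+1/k}\leq C\varpi(f).
\]
Let $T$ be the sum of the graphs over $B_1$ of $0$ and of $x\mapsto(f(x_1),0,\dots,0)$. On each graph let $\omega$ be the covector dual to the orienting $m$-vector. The two definitions agree where the graphs meet, since $f'=0$ on $\mathcal K$.

On each graph $\omega$ is Lipschitz. If $p$ lies on the first graph and $q$ lies on the second, above $x$, then
\[
|\omega_p-\omega_q|\leq C|f'(x_1)|\leq C\varpi(f(x_1))\leq C\varpi(|p-q|).
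\]
Extend the coefficients of $\omega$ to $\R^{m+n}$ with the same modulus, and project onto the covectors of comass at most $1$. The result semicalibrates $T$. Every point $(x,0)$ with $x\in B_1$ and $x_1\in\mathcal K$ has density $2$ and is a limit of points of density $1$, so it is singular. These points form a set of positive $\cH^m$ measure.
\end{proof}

\end{document}
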